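# Construction of $C^2$ norms from $C^2$ bump functions in Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a separable Banach space which does not contain $c_0$ and has a $C^2$ bump function has an equivalent $C^2$ norm. This solves, at order two, the problem of smooth bumps versus smooth norms for such spaces, and in particular for all separable reflexive spaces. We also show that on such a space every convex function with Lipschitz derivative is approximated by convex $C^2$ functions with a comparable bound on the second derivative.

## 0. Introduction and Notations

A *bump function* on a real Banach space $X$ is a nonzero function with bounded support. An equivalent norm which is $C^k$ away from the origin, in the Fréchet sense, gives a $C^k$ bump function. This paper is concerned with the converse.

For $k=1$ and $X$ separable the converse is classical, since both properties are equivalent to the separability of $X^*$ (Ch. II of [DGZ]). It fails for nonseparable spaces [H]. For separable spaces and $k\ge2$ it is a long-standing problem of renorming theory (see [DGZ], [HJ], [GMZ]).

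As far as we know, the best positive result for $k=2$ is the 1983 theorem of Fabian, Whitfield and Zizler [FWZ]. If $X$ is separable, does not contain $c_0$, and has a bump function with locally Lipschitz derivative, then $X$ has an equivalent twice *Gâteaux* differentiable norm whose derivative is Lipschitz on the sphere. A $C^2$ norm cannot be obtained from that conclusion alone: $(\bigoplus_n\ell_4^n)_{\ell_2}$ satisfies it and has no twice Fréchet differentiable bump function [DGJ]. The approximation theorems of [DFH] and [HT] do not help either, because they start from a smooth norm.

We prove the following.

**Theorem 0.** *Let $X$ be a separable Banach space which contains no isomorphic copy of $c_0$. Then $X$ has a $C^2$ bump function if and only if it has an equivalent $C^2$ norm. In that case every equivalent norm is the limit, uniformly on bounded sets, of uniformly convex $C^2$ norms whose second derivatives are bounded on the unit sphere.*

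In particular, every separable space with a separating polynomial has a $C^2$ norm. In the last assertion of the theorem, "bounded" cannot be replaced by "uniformly continuous", even in Hilbert space [V]. We make no claim about spaces containing $c_0$, nonseparable spaces, or $k\ge3$.

The proof has two parts. In Section 2 the bump function is turned into a convex function whose second differences are locally dominated by quadratic forms, up to a small error. In Section 3 this function is used in a convexity preserving operation which halves a bound on the local oscillation of second differences, and the operation is iterated.

Several tools come from earlier work. Locally finite suprema built from quotients by finite-dimensional subspaces are adapted from [DFH] and [HT], and convolution in countably many directions is taken from [FWZ]. Formula (9) is a variant of the proximal average of [BGLW]. Localization by the convexity defect of a rotund norm appears in [C].

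We now fix the notation. Until the end of the proof of Theorem 0, $X$ is separable and infinite-dimensional, does not contain $c_0$, and has a $C^2$ bump function. By [FWZ], it has an equivalent norm $\|\cdot\|_1$ whose square has Lipschitz derivative. Hence $X$ is superreflexive and of type 2, and $X^*$ is of cotype 2. By [E], $X$ also has an equivalent uniformly convex norm $\|\cdot\|_2$. We use the norm
$$N(x)=\|x\|^2:=\sum_{k\ge1}2^{-k}\inf_{y\in X}\big\{\|y\|_2^2+k\|x-y\|_1^2\big\}.$$
The infima converge to $\|\cdot\|_2^2$ uniformly on bounded sets. If the midpoint convexity defect of $N$ tends to zero along two bounded sequences, so does that of each infimum, and hence that of $\|\cdot\|_2^2$. Thus $\|\cdot\|$ is uniformly convex. Balls $B(x,r)$ are open.

Put $\Delta_hf(x)=f(x+h)+f(x-h)-2f(x)$. Let $f$ be continuous on an open set $U$, and let $p$ be even and 2-homogeneous. We write
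$$f''\le p\quad\text{if}\quad \Delta_hf(x)\le2p(h)\ \text{ whenever }[x-h,x+h]\subset U.$$
Lower and two-sided bounds are written in the same way. A bound holds *along* a subspace $Z$ if it holds for $h\in Z$. These conditions are local and pass to pointwise limits. Our norm satisfies $0\le N''\le MN$ for some constant $M$.

We call $f$ *regular* if it has a locally Lipschitz Fréchet derivative. For such $f$, the bound $f''\le p$ means that $\frac12\frac{d^2}{dt^2}f(x+th)\le p(h)$ almost everywhere on each line, so the chain rule is available. A continuous convex function with $f''\le cN$ is regular. If $f$ is regular and $|f''|\le cN$ on a ball, then on that ball
$$|f(x+h)-f(x)-f'(x)h|\le c\|h\|^2,\qquad \operatorname{Lip}(f')\le6c. \tag{1}$$
The second estimate follows by comparing the first at $x$, $x+h$ and $x+h+k$, with $\|k\|=\|h\|$ small.

A *form* is a continuous quadratic form, and it is *positive* if it is nonnegative. The *essential norm* $\|Q\|_e$ of a positive form is the infimum of $\|Q|_Z\|$ over the closed subspaces $Z$ of finite codimension. It is subadditive and vanishes on forms of finite rank.

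Let $a,b>0$ and let $f$ be regular on an open set. We write $f\in\mathcal U(a,b)$, respectively $f\in\mathcal S(a,b)$, if every point has a neighbourhood on which
$$f''\le Q+b'N,\qquad\text{respectively}\qquad A\le f''\le A+Q+b'N. \tag{2}$$
Here $A$ and $Q$ are positive forms, $\|Q\|_e<a$ and $0\le b'<b$, and all three may depend on the point. If one can always take $A\le A_0$, we write $f\in\mathcal S(a,b;A_0)$. A convex member of $\mathcal U(a,b)$ belongs to $\mathcal S(a,b;0)$. These classes are invariant under translations, addition of affine functions, and the scalings $f\mapsto s^2f(\cdot/s)$.

Finally, $\operatorname{osc}f$ is the infimum of the $\eta$ such that every point has a neighbourhood on which $|f''-P|\le\eta N$ for some form $P$.

**Fact.** *A regular function with $\operatorname{osc}f=0$ is of class $C^2$.*

Indeed, fix $x$ and let $P_\eta$ be the corresponding forms. Since $\|P_\eta-P_{\eta'}\|\le\eta+\eta'$, they converge to a form $P_x$ as $\eta\to0$. By (1), $(f-P_\eta)'$ is $6\eta$-Lipschitz near $x$. Hence $f'$ is Fréchet differentiable at $x$, and $\frac12D^2f(x)=P_x$. Continuity follows from $\|P_y-P_\eta\|\le\eta$ for $y$ near $x$.

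## 1. The auxiliary results

A *mean* is a $C^2$ function $\Psi:\mathbb R^k\to\mathbb R$, nondecreasing in each variable, such that $\Psi(s_1+c,\dots,s_k+c)=\Psi(s)+c$. Compositions of means are means, and the same holds for convex means.

**Lemma 1.** (a) *Let $\Psi$ be a mean, let $f_1,\dots,f_k$ be regular, and put $f=\Psi(f_1,\dots,f_k)$. Then $\operatorname{osc}f\le\max_i\operatorname{osc}f_i$. If all the $f_i$ belong to $\mathcal U(a,b)$, so does $f$. If $\Psi$ is convex, the same is true for $\mathcal S(a,b)$ and $\mathcal S(a,b;A_0)$.*

(b) *Let $v\in\mathcal S(a,b;A_0)$ be strictly convex and coercive on $X$, and let $E$ be a finite-dimensional subspace. Then $v_E(x)=\min_{e\in E}v(x+e)$ belongs to $\mathcal S(a,b;A_0)$.*

*Proof of Lemma 1.* (a) Almost everywhere on each line,
$$f''=\sum_ip_i(x)f_i''+R_x,\qquad R_x(h)=\tfrac12\sum_{i,j}\partial_{ij}\Psi\cdot(f_i'(x)h)(f_j'(x)h).$$
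The weights $p_i=\partial_i\Psi(f_1,\dots,f_k)$ are continuous, nonnegative, and sum to 1. The forms $R_x$ depend continuously on $x$ in norm. Freezing $p_i$ and $R$ at a point $x_0$ therefore costs an arbitrarily small multiple of $N$ near $x_0$. Moreover, $R_{x_0}$ is dominated by a positive form of finite rank. This proves the assertions on $\operatorname{osc}$ and $\mathcal U$.

If $\Psi$ is convex, then $R_x\ge0$. Take $A_i,Q_i,b_i'$ as in (2) at $x_0$. For small $\eta>0$, the form $A=\sum_i(p_i(x_0)-\eta)_+A_i$ satisfies, near $x_0$,
$$A\le f''\le A+\sum_ip_i(x_0)Q_i+R_{x_0}+\big(\max_ib_i'+O(\eta)\big)N.$$
Also $A\le A_0$ if all $A_i\le A_0$.

(b) The function $v_E$ is convex and continuous. The minimizer $e(x)$ is unique, and it is continuous by compactness. So for $x$ near $x_0$, the point $x+e(x)$ stays in a ball where (2) holds for $v$. Keeping $e(x)$ fixed gives $v_E''\le A+Q+b'N$. Comparing the minimizers at $x\pm h$ with their midpoint gives $v_E''\ge A_E$, where $A_E(h)=\inf_{e\in E}A(h+e)$.

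Write $A=\|J\cdot\|_H^2$ with $H$ a Hilbert space, and let $\Pi$ be the orthogonal projection onto $JE$. Then $A_E=\|(I-\Pi)J\cdot\|_H^2\le A_0$, and $A-A_E$ is a positive form of finite rank. ∎

**Lemma 2.** *Let $f$ and $F_n$ $(n\in\mathbb N)$ be continuous on an open set $U$. Suppose that for every $x\in U$,*
$$\sup_nF_n(x)>f(x)\ge\limsup_{n\to\infty,\ y\to x}F_n(y).$$
*Given $\omega>0$, there is a function $\Phi$ with $\sup F_n\le\Phi\le\sup F_n+\omega$ which is locally a convex mean of finitely many $F_n$. If $U=X$ and the $F_n$ are weakly lower semicontinuous, so is $\Phi$.*

*Proof of Lemma 2.* Let $\theta(s)=(1+s)_+^3$ and $\omega_n=2^{-n}\omega$. Put
$$\Phi(x)=\inf\Big\{t:\ \sum_n\theta\Big(\frac{F_n(x)-t}{\omega_n}\Big)\le1\Big\}.$$
The two bounds on $\Phi$ are immediate. Given $x$, there are $\kappa>0$, indices $n\le k$, and a neighbourhood of $x$ on which $F_n>f(x)+\kappa>F_m+\omega_m$ for all $m>k$.

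On this neighbourhood $\Phi=\Psi(F_1,\dots,F_k)$, where $\Psi(s)$ is the unique solution $t$ of $\sum_{i\le k}\theta((s_i-t)/\omega_i)=1$. The implicit function theorem shows that $\Psi$ is a mean. It is convex because its epigraph is convex.

Finally, $\{\Phi\le t\}=\{\sum_n\theta((F_n-t)/\omega_n)\le1\}$, which gives the last assertion. ∎

Fix linearly independent unit vectors $e_i$ with dense span $E_\infty$. Let $\xi_i$ be independent random variables with a common $C^\infty$ density supported in $[-1,1]$. The law $\nu$ of $\sum_{i\ge1}2^{-i}\xi_ie_i$ has compact support in the closed unit ball. Put
$$f_\tau(x)=\int f(x+\tau y)\,d\nu(y).$$

**Lemma 3.** *Let $f$ be regular on $B(x_0,2r)$ and let $0<\tau<r$. Then $f_\tau$ is regular on $B(x_0,r)$, and the following hold there.*

(a) *If $f\in\mathcal S(a,b)$, then $f_\tau\in\mathcal S(a,b)$ and $\operatorname{osc}f_\tau\le9(a+b)$.*

(b) *Let $Z$ be a closed subspace of finite codimension. If $|f''|\le cN$ along $Z$ and $\|f'\|\le\kappa$, then $|f_\tau''|\le(9c+C_{Z,\tau}\kappa)N$, where $C_{Z,\tau}$ does not depend on $f$.*

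*Proof of Lemma 3.* Regularity follows from the compactness of $\operatorname{supp}\nu$. Integration by parts gives finite signed measures $\nu_e$ on $\operatorname{supp}\nu$, linear in $e\in E_\infty$, such that $\partial_ef_\tau(x)=\tau^{-1}\int f(x+\tau y)\,d\nu_e(y)$. Thus $\partial_ef_\tau$ is $C^1$, and
$$(\partial_ef_\tau)'(x)=\tau^{-1}\int f'(x+\tau y)\,d\nu_e(y). \tag{3}$$

Given $Z$, there is a finite-dimensional $E\subset E_\infty$ such that every $h\in X$ can be written as
$$h=e+h',\qquad e\in E,\quad h'\in Z,\quad\|e\|\le2\|h\|.$$
Indeed, the image of $E_\infty\cap B(0,2)$ in $X/Z$ is convex and dense in the ball of radius 2. So it contains the vertices of a polytope containing the unit ball.

Suppose that $z$ is regular, that $|z''|\le cN$ along $Z$, and that $\operatorname{Lip}(\partial_ez)\le\kappa\|e\|$ for $e\in E$. For small $h$,
$$\Delta_hz(x)-\Delta_{h'}z(x)=\int_0^1\big[\partial_ez(x+h'+se)-\partial_ez(x-h'-se)\big]\,ds.$$
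Since $\|h'+se\|\le3\|h\|$, we obtain
$$|z''|\le(9c+6\kappa)N. \tag{4}$$
Together with (3), this proves (b).

For (a), fix $x$ and cover $x+\tau\operatorname{supp}\nu$ by finitely many balls on whose doubles (2) holds. Partitioning $\nu$ accordingly and averaging gives (2) for $f_\tau$ near $x$. Denote the resulting data by $A,Q,b'$.

The bilinear form $(e,h)\mapsto(\partial_ef_\tau)'(x)h$ on $E_\infty\times E_\infty$ is symmetric, and it is bounded by a local Lipschitz constant of $f_\tau'$. Let $H$ be its continuous extension, and put $P(h)=\frac12H(h,h)$. Then $A\le P\le A+Q+b'N$ on $E_\infty$, and hence on $X$.

Choose $Z$ on which $Q\le aN$. The function $z=f_\tau-P$ satisfies $|z''|\le(a+b)N$ along $Z$ near $x$. For $e\in E$, the derivative $(\partial_ez)'$ is continuous and vanishes at $x$. So (4) applies near $x$ with arbitrarily small $\kappa$. ∎

## 2. The convex kernel

The next theorem is the only place where the continuity of the second derivative of the bump function is used. Its point is that $C_0$ does not depend on $b$.

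**Theorem 4.** *There is a constant $C_0$ with the following property. For every $b>0$ there is a strictly convex Lipschitz function $v:X\to[0,\infty)$ in $\mathcal U(C_0,b)$ such that $v(0)=0$ and $v(x)\ge4$ for $\|x\|\ge1$.*

*Proof of Theorem 4.* We first construct a $C^2$ function $g$ such that
$$g(0)=0,\qquad g\ge N-1,\qquad|g''|\le C_1N. \tag{5}$$
Let $\varphi$ be the inverse square of a $C^2$ bump function, with the value $+\infty$ at its zeros. It is lower semicontinuous and bounded below, and has bounded domain. Since $X$ is reflexive, Stegall's variational principle [S] gives $\xi\in X^*$ such that $\varphi-\xi$ has a strong minimum at some point $x_0$.

Put $\psi(h)=\varphi(x_0+h)-\varphi(x_0)-\xi(h)$. For small $r$, this function has bounded first and second derivatives on $B(0,2r)$, and $\inf_{\|h\|\ge r}\psi(h)>0$. Composing $\psi(r\,\cdot)$ with a smooth cutoff gives a $C^2$ function $\zeta:X\to[0,1]$ with bounded second derivative, equal to 0 near the origin and to 1 for $\|x\|\ge1$. Take
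$$g(x)=\sum_{k\ge0}4^{k+1}\zeta(2^{-k}x).$$
The sum is locally finite, and at each point only boundedly many terms have nonzero second derivative. So (5) holds.

By Kwapień's theorem, an operator $T$ from a space of type 2 to a space of cotype 2 factors as $T=VU$ through a Hilbert space, with $\|U\|^2=\|V\|^2\le C\|T\|$ and $C$ depending only on the spaces (Ch. 3 of [P]). For $T:X\to X^*$ this gives
$$|\langle Th,h\rangle|\le\tfrac12(\|Uh\|^2+\|V^*h\|^2).$$
Hence there are a constant $C_2$ and positive forms $Q_y\ge\frac12D^2g(y)$ with $\|Q_y\|\le C_2$ for all $y\in X$.

Fix $0<b\le1$. We need two claims, whose proofs are postponed.

**Claim 4.1.** *There is a weakly lower semicontinuous function $\Phi_0\in\mathcal U(C_2+1,(M+1)b)$ on $X$ such that $\Phi_0\ge g$ and $\Phi_0(0)\le1$.*

Let $(\varphi_k)$ be dense in $X^*$, and choose $\varepsilon_k>0$ with $\sum\varepsilon_k(1+\|\varphi_k\|^2)\le b$. Put $\Phi=\Phi_0+bN$. For a Borel probability measure $\mu$ on $X$ with finite second moment and barycentre $\bar\mu$, define
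$$I(x,\mu)=\int\Phi\,d\mu+\pi(\mu)+\|x-\bar\mu\|,\qquad\pi(\mu)=\sum_k\varepsilon_k\Big|\int e^{i\varphi_k}\,d\mu\Big|^2.$$
The functional $I$ is jointly convex. So $v_1(x)=\inf_\mu I(x,\mu)$ is convex and 1-Lipschitz. The Dirac measure at 0 and Jensen's inequality give
$$v_1(0)\le2,\qquad v_1(x)\ge\|x\|-2. \tag{6}$$

**Claim 4.2.** *The infimum is attained at a unique measure $\mu_x$. For every bounded norm continuous function $\chi$, the map $x\mapsto\int\chi\,d\mu_x$ is continuous.*

Fix $x_0$ and a compact set of $\mu_{x_0}$-measure greater than $1/2$. Cover it by finitely many balls $B(z_j,r_j)$ such that, on $B(z_j,2r_j)$, the function $\Phi$ is bounded and
$$\Phi''\le Q_j+(2M+1)bN,$$
where $Q_j$ is a positive form with $\|Q_j\|_e<C_2+1$.

Take continuous functions $\chi_j\ge0$ vanishing outside $B(z_j,r_j)$, whose sum $\chi$ is at most 1 and equals 1 on the compact set. Put $m_j(x)=\int\chi_j\,d\mu_x$ and $m=\sum_jm_j(x)$. By Claim 4.2, for $x$ near $x_0$ we have $m>1/2$ and $m_j(x)\le\lambda_j$, where the $\lambda_j$ are constants with $\sum\lambda_j\le5/4$.

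Let $\mu^h$ be obtained from $\mu_x$ by translating the part $\chi\mu_x$ by $h/m$ and leaving the rest in place. Its barycentre is $\bar\mu_x+h$. Moreover,
$$\int e^{i\varphi_k}\,d\mu^h=\alpha+\alpha'e^{i\varphi_k(h)/m},\qquad|\alpha|\le1-m,\quad|\alpha'|\le m,$$
with $\alpha,\alpha'$ independent of $h$. It follows that $\pi(\mu^h)+\pi(\mu^{-h})-2\pi(\mu_x)\le2bN(h)$. Testing the infima at $x\pm h$ with $\mu^{\pm h}$, we get for small $h$
$$\tfrac12\Delta_hv_1(x)\le4\sum_j\lambda_jQ_j(h)+(8M+5)bN(h).$$
Thus $v_1\in\mathcal U(5(C_2+1),(8M+6)b)$.

By (6), the function
$$v(x)=\tfrac12\big(v_1(8x)+v_1(-8x)\big)-v_1(0)+b\big(\sqrt{1+N(x)}-1\big)$$
is nonnegative, vanishes at 0, and is at least 4 for $\|x\|\ge1$. It is strictly convex and Lipschitz. It belongs to $\mathcal U(320(C_2+1),C'b)$, where $C'$ depends only on $M$. Since $b$ was arbitrary, the theorem follows. ∎

*Proof of Claim 4.1.* Let $\rho(y)$ be the largest $r\le1$ such that $\frac12D^2g$ has oscillation at most $b$, in norm, on $B(y,r)$. The function $\rho$ is positive and 1-Lipschitz. By Taylor's formula,
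$$g(y+h)-g(y)-g'(y)h\le\begin{cases}Q_y(h)+bN(h)&\text{if }\|h\|\le\rho(y),\\ C_1N(h)&\text{for all }h.\end{cases} \tag{7}$$

Let $(y_i)$ be dense in $X$, with $y_1=0$. Choose finite sets $W_n$ of norm one functionals such that $\max_{\phi\in W_n}|\phi(e)|\ge\frac34\|e\|$ on $\operatorname{span}\{y_1,\dots,y_n\}$. Put
$$c_{i,\phi}(y_i+h)=g(y_i)+g'(y_i)h+Q_{y_i}(h)+bN(h)+4C_1\phi(h)^2,$$
$$G_n=\min_{i\le n}\ \max_{\phi\in W_n}c_{i,\phi}.$$
Each $c_{i,\phi}$ is convex and belongs to $\mathcal U(C_2+1,(M+1)b)$.

Fix $x$, and take $n$ so large that $s=\min_{j\le n}\|x-y_j\|\le\rho(x)/14$. Let $i\le n$. If $\|x-y_i\|\le\rho(x)/2$, then $\|x-y_i\|\le\rho(y_i)$ and the first line of (7) applies. Otherwise
$$\max_{\phi\in W_n}|\phi(x-y_i)|\ge\tfrac34\|x-y_i\|-\tfrac74s\ge\tfrac12\|x-y_i\|,$$
and we use the second line. In both cases $\max_\phi c_{i,\phi}(x)\ge g(x)$. Hence $G_n(x)\ge g(x)$.

On the other hand, for $n\ge i$,
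$$G_n(y)\le g(y_i)+\|g'(y_i)\|\,\|y-y_i\|+(C_2+b+4C_1)\|y-y_i\|^2.$$
Taking $y_i$ close to $x$ gives $\limsup_{n\to\infty,\,y\to x}G_n(y)\le g(x)$. Taking $i=1$ gives $G_n(0)\le0$.

Replace the maximum and minimum in $G_n$ by the means $\pm\lambda^{-1}\log\sum_je^{\pm\lambda s_j}$, with $\lambda$ large, and add a constant. This gives functions $F_n$ with
$$G_n+2^{-n-1}\le F_n\le G_n+2^{-n}.$$
They are weakly lower semicontinuous, being continuous nondecreasing functions of the $c_{i,\phi}$. Apply Lemma 2 with $f=g$ and $\omega=1/2$. The resulting function $\Phi_0$ belongs to the required class by Lemma 1(a). ∎

*Proof of Claim 4.2.* A probability measure is determined by the values of its characteristic functional at the $\varphi_k$. So $\pi$ is strictly convex, and there is at most one minimizer.

Suppose that $x_n\to x$ and $I(x_n,\mu_n)\to v_1(x)$. We show that a subsequence of $(\mu_n)$ converges, against bounded norm continuous functions, to a minimizer of $I(x,\cdot)$. This gives both existence and continuity.

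Consider the metric $d(y,z)=\sum_k2^{-k}\min\{1,|\varphi_k(y-z)|\}$. Bounded weakly closed sets are $d$-compact, and $d$ has the same Borel sets as the norm. Since $\Phi_0\ge N-1$, both $\Phi_0$ and $N$ are $d$-lower semicontinuous. The second moments of the $\mu_n$ are bounded, so these measures are tight for $d$.

We pass to a subsequence and use the theorems of Prokhorov and Skorokhod (Ch. 11 of [Du]). They give random variables $Y_n$ with laws $\mu_n$ which converge almost surely in $d$ to some $Y$. Let $\mu$ be the law of $Y$.

The sequence $(Y_n)$ is bounded in $L_2(X)$, and $\varphi_k(Y_n)\to\varphi_k(Y)$ almost surely for every $k$. Hence $Y_n\to Y$ weakly in $L_2(X)$, and $\bar\mu_n\to\bar\mu$ weakly in $X$. Using also Fatou's lemma, we see that each of the four terms
$$\int\Phi_0\,d\mu_n,\qquad b\int N\,d\mu_n,\qquad\pi(\mu_n),\qquad\|x_n-\bar\mu_n\|$$
has lower limit at least its value at $(x,\mu)$. Their sum tends to $v_1(x)\le I(x,\mu)$. Therefore $\mu$ is a minimizer and each term converges to that value.

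In particular $\|Y_n\|_{L_2(X)}\to\|Y\|_{L_2(X)}$. Since $L_2(X)$ is uniformly convex [Da], $Y_n\to Y$ in the norm of $L_2(X)$. The claim follows. ∎

## 3. The approximation results

**Theorem 5.** *There is a constant $C$ with the following property. Let $f_0$ be a continuous convex function on $X$ with $f_0''\le\beta N$, where $\beta>0$, and let $\varepsilon>0$. Then there is a convex $C^2$ function $f$ on $X$ such that*
$$f_0\le f\le f_0+\varepsilon(1+N)\qquad\text{and}\qquad f''\le C\beta N.$$

*Proof of Theorem 5.* Put $\Lambda=16C_0$ and $K=6(\Lambda+1)$. We iterate the following lemma.

**Lemma 5.1.** *There is a constant $C_3$ with the following property. Let $f\in\mathcal S(\Lambda\beta,\beta)$ on $X$, with $\operatorname{osc}f\le K\beta$, and let $\gamma>0$. Then there is $f^+\in\mathcal S(\Lambda\beta/2,\beta/2)$ on $X$ such that*
$$\operatorname{osc}f^+\le K\beta/2,\qquad f\le f^+\le f+\gamma(1+N),\qquad|(f^+-f)''|\le C_3\beta N.$$

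Let $\beta_k=2^{1-k}\beta$. The function $f_0$ satisfies the hypotheses of the lemma with parameter $\beta_0$. Define $f_{k+1}=f_k^+$, using $\beta_k$ and $\gamma=2^{-k-1}\varepsilon$. The $f_k$ converge uniformly on bounded sets to a convex function $f$ with $f_0\le f\le f_0+\varepsilon(1+N)$, and
$$|(f-f_k)''|\le2C_3\beta_kN.$$
For $k=0$ this gives $f''\le(1+4C_3)\beta N$, so $f$ is regular. For every $k$ it gives $\operatorname{osc}f\le(K+2C_3)\beta_k$. By the Fact, $f$ is $C^2$. ∎

It remains to prove Lemma 5.1. We begin with a local version, in which the second order bounds do not depend on the precision $\delta$.

**Lemma 5.2.** *Let $u$ be continuous and convex on $B(0,3r)$, with $u''\le Q+\beta N$ for a positive form $Q$ and some $\beta>0$. Let $0<t<1$. For every $\delta>0$ there is a function $\tilde u$ on $B(0,r)$ such that*
$$u\le\tilde u\le u+\delta,\qquad\tilde u''\le t^{-1}\big(2Q+(M+1)\beta N\big),$$
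$$\tilde u\in\mathcal S\big(2C_0\beta+82t\|Q\|_e,\ 3t\beta\big).$$

*Proof of Lemma 5.2.* Consider the equivalent norm given by $|h|^2=Q(h)+\beta N(h)$. Take $v\in\mathcal U(C_0,t)$ from Theorem 4, and put
$$k(z)=18\big(\sqrt{1+Q(z)}-1\big)+v(\sqrt{2\beta}\,z).$$
This function is nonnegative, strictly convex and $L$-Lipschitz for some $L$, and $k(0)=0$. If $|z|\ge1$, then $Q(z)\ge1/2$ or $2\beta N(z)\ge1$, so $k(z)\ge4$.

Half the second derivative of the first summand is
$$H_z(h)=9\,\frac{(1+Q(z))Q(h)-Q(z,h)^2}{(1+Q(z))^{3/2}},$$
where $Q(z,h)$ is the associated bilinear form. We have $9(1+Q(z))^{-3/2}Q\le H_z\le9Q$, and $|H_z-H_{z_0}|\le o(1)Q$ as $z\to z_0$. So for each $\eta>0$,
$$(1-\eta)H_{z_0}\le H_z\le(1+\eta)H_{z_0}\quad\text{for $z$ near }z_0.$$
It follows that $k$ belongs to $\mathcal S_0:=\mathcal S(2C_0\beta,2t\beta;9Q)$.

We first find a function $\Phi\in\mathcal S_0$ on $B(0,2r)$ with $u\le\Phi\le u+\delta$. Let $E_n=\operatorname{span}\{e_1,\dots,e_n\}$ and $\delta_n=2^{-n-3}\delta$. The tangent functions $T_y(x)=u(y)+u'(y)(x-y)$ satisfy
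$$T_y(x)\le u(x)\le T_y(x)+|x-y|^2.$$
By compactness, there is a finite set $\mathcal L_n$ of tangent functions such that, for each $y\in E_n$ with $\|y\|\le5r/2$, some $\ell\in\mathcal L_n$ satisfies $\ell\ge T_y-\delta_n$ on $B(0,2r)$.

Fix $s_0>0$ with $2rLs_0\le\delta/4$. Let $S_n=\{2^{-j}s_0:0\le j\le j_n\}$, with $j_n$ chosen so that $(\min S_n)^2\le\delta_n$. Consider the functions
$$F_{n,\ell,s}(x)=\ell(x)+3\delta_n+s^2k_{E_n}(x/s)\qquad(n\in\mathbb N,\ \ell\in\mathcal L_n,\ s\in S_n).$$
They belong to $\mathcal S_0$ by Lemma 1(b). On $B(0,2r)$ they satisfy
$$F_{n,\ell,s}\le u+3\delta_n+Ls_0\operatorname{dist}(\cdot,E_n)\le u+\delta/2. \tag{8}$$

Fix $x\in B(0,2r)$. For large $n$, its $|\cdot|$-nearest point $y$ in $E_n$ satisfies $\|y\|\le5r/2$ and $d:=|x-y|\le s_0$. For the corresponding $\ell$ we have $u(x)\le\ell(x)+\delta_n+d^2$. If $d\le\min S_n$, then $d^2\le\delta_n$. Otherwise there is $s\in S_n$ with $s\le d\le2s$, and then $s^2k_{E_n}(x/s)\ge4s^2\ge d^2$. In both cases $F_{n,\ell,s}(x)>u(x)$ for some $s$.

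There are only finitely many functions for each $n$, so (8) gives the other hypothesis of Lemma 2. That lemma, with $\omega=\delta/2$, and Lemma 1(a) provide $\Phi$.

We have no uniform upper bound on $\Phi''$, because of the terms of finite rank. To obtain one, put, for $x\in B(0,r)$,
$$\tilde u(x)=\min_{\|w\|\le r/2}J(x,w),\qquad J(x,w)=(1-t)\Phi(x+tw)+t\,u\big(x-(1-t)w\big)+t|w|^2. \tag{9}$$
The functions $\Phi$ and $u$ are convex and bounded on $B(0,2r)$, so they are Lipschitz on $B(0,3r/2)$. Thus $J$ is jointly convex and Lipschitz. It contains the summand $t\beta N(w)$, so by uniform convexity the minimizer $w(x)$ exists, is unique and is continuous.

We have $J(x,w)\ge u(x)+t|w|^2$ and $J(x,0)\le u(x)+\delta$. Hence $\tilde u$ is convex, $u\le\tilde u\le u+\delta$, and $t|w(x)|^2\le\delta$. We may assume that $\delta$ is small enough to give $\|w(x)\|\le r/4$.

For small $h$, test the minima at $x\pm h$ with $w(x)\mp h/t$. The argument of $\Phi$ does not move, and that of $u$ moves by $\pm h/t$. This gives $\tilde u''\le t^{-1}(2Q+(M+1)\beta N)$.

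Now let $x$ vary near a fixed point. Then $x+tw(x)$ stays in a ball on which
$$A\le\Phi''\le A+Q'+b'N,\qquad A\le9Q,\quad\|Q'\|_e<2C_0\beta,\quad b'<2t\beta.$$
Testing with $w(x)$ itself gives
$$\tilde u''\le(1-t)A+Q'+tQ+(b'+t\beta)N. \tag{10}$$

For the lower bound, write the minimizers at $x\pm h$ as $w\pm w'$. Since $\tilde u(x)\le J(x,w)$,
$$\tfrac12\Delta_h\tilde u(x)\ge(1-t)A(h+tw')+tQ(w')\ge(1-t)\Big(A(h+tw')+\frac t9A(w')\Big)\ge\frac{1-t}{1+9t}A(h).$$
The last step follows from $\sqrt{A(h)}\le\sqrt{A(h+tw')}+t\sqrt{A(w')}$ and the Cauchy–Schwarz inequality.

Let $\tilde A=\frac{1-t}{1+9t}A$. Then $(1-t)A-\tilde A\le9tA\le81tQ$. With (10), this yields
$$\tilde A\le\tilde u''\le\tilde A+(Q'+82tQ)+(b'+t\beta)N,$$
which proves the lemma. ∎

*Proof of Lemma 5.1.* We may assume that $\gamma M\le\beta/4$.

**Claim 5.3.** *There is a constant $C_4$, independent of $f$ and $\beta$, such that every $y\in X$ is the centre of a ball $B_y$ with the following property. For every $\delta>0$ there is $\hat f\in\mathcal S(\Lambda\beta/4,\beta/4)$ on $B_y$ with*
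$$\operatorname{osc}\hat f\le\tfrac94(\Lambda+1)\beta,\qquad|\hat f-f|\le\delta,\qquad\|\hat f'-f'\|\le\delta,\qquad|(\hat f-f)''|\le C_4\beta N.$$

*Proof of Claim 5.3.* Choose a ball $B(y,3r)$ on which
$$A\le f''\le A+Q+\beta N,\qquad|f''-P|\le2K\beta N,$$
where $A,Q$ are positive forms, $\|Q\|_e<\Lambda\beta$, and $P$ is a form. Choose a closed subspace $Z$ of finite codimension on which $Q\le\Lambda\beta N$. Let $B_y=B(y,r/4)$. Since $f'$ is Lipschitz on $B(y,3r)$, we can fix $\tau<r/4$ such that $f_\tau-f$ and its derivative are bounded by $\delta/2$ on $B_y$. Note that $|(f_\tau-f)''|\le4K\beta N$ there.

Apply Lemma 5.2, translated to $y$, to $u=f-A$, with $t=1/656$ and a precision $\delta'$ still to be chosen. Then $\tilde u\in\mathcal S(\Lambda\beta/4,\beta/4)$. Along $Z$,
$$|(\tilde u-u)''|\le c\beta N,\qquad c=656(2\Lambda+M+1).$$
In all directions we have $|(\tilde u-u)''|\le c'N$ with $c'$ independent of $\delta'$. By (1),
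$$\|(\tilde u-u)'\|\le\delta'/s+c's\quad\text{on }B(y,r/2),\qquad0<s<r/2.$$
So this derivative tends uniformly to zero with $\delta'$.

Put $\hat f=(A+\tilde u)_\tau$. Its class and oscillation are given by Lemma 3(a). We have $\hat f-f=(\tilde u-u)_\tau+(f_\tau-f)$. For small $\delta'$, the remaining estimates follow from this identity and Lemma 3(b), with $C_4=9c+1+4K$. ∎

We now glue these local functions. The function $D_y(x)=N(x)-N(y)-N'(y)(x-y)$ is convex and nonnegative, and it vanishes at $y$. By uniform convexity, $\{D_y\le2c_y\}\subset B_y$ for some $c_y>0$. Countably many of the open sets $\{D_y<c_y/2\}$ cover $X$. Denote them by $V_j$, and the corresponding data by $B_j,D_j,c_j$.

Let $L_j=1+\sup_{B_j}\|D_j'\|$. Choose $\sigma_j\in(0,\gamma]$ tending to zero so fast that $(\sigma_jL_j)$ decreases and
$$\sum_j2\sigma_jc_j\le\gamma,\qquad\sum_{i>j}2\sigma_ic_i\le\omega_j:=\frac{\sigma_jc_j}8,\qquad\sum_j\frac{16\sigma_jL_j^2}{c_j}\le\beta. \tag{11}$$
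Only now take $\hat f_j$ from Claim 5.3, with $\delta=\sigma_j\min\{1,c_j/4\}$. On $B_j$ put
$$z_j=\hat f_j-f+\sigma_j(c_j-D_j).$$
Then
$$z_j\le\tfrac54\sigma_jc_j,\qquad\|z_j'\|\le\sigma_jL_j,\qquad|z_j''|\le(C_4+1)\beta N.$$
Moreover, $z_j\ge2\omega_j$ on $V_j$, and $z_j\le-\omega_j$ where $D_j\ge2c_j$.

Fix a convex $C^2$ function $\chi$ on $\mathbb R$ with $\chi(s)=s_+$ for $|s|\ge1$ and with second derivative at most 1. It satisfies $s_+\le\chi(s)\le s_++1$. Consider the convex means
$$\Psi_j(p,q)=q+\omega_j\chi\big((p-q)/\omega_j\big).$$
For fixed $n$, set $m_{n+1}=0$ and define, for $j=n,\dots,1$,
$$m_j=\Psi_j(z_j,m_{j+1})\ \text{ on }B_j,\qquad m_j=m_{j+1}\ \text{ on }\{D_j>2c_j\}.$$
The two formulas agree on the overlap because $m_{j+1}\ge0$. So $m_j$ is regular on $X$. By backward induction,
$$0\le m_j-m_{j+1}\le2\sigma_jc_j,\qquad\|m_j'\|\le\sigma_jL_j.$$
On lines in $B_j$, $m_j''$ is a convex combination of $z_j''$ and $m_{j+1}''$, plus a nonnegative term bounded by
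$$\frac{(2\sigma_jL_j)^2}{2\omega_j}N=\frac{16\sigma_jL_j^2}{c_j}N.$$
Hence (11) gives, for every $n$,
$$0\le m_1\le\gamma,\qquad|m_1''|\le(C_4+2)\beta N. \tag{12}$$

On $V_j$ we have $z_j-m_{j+1}\ge\omega_j$, and therefore $m_j=z_j$. So the restriction of $m_1$ to $V_j$ is the same for all $n\ge j$. Let $m$ be this locally stationary limit, and put
$$f^+=f+\gamma N+m.$$
By (12), $f\le f^+\le f+\gamma(1+N)$ and $|(f^+-f)''|\le(C_4+3)\beta N$.

Near a point of $V_j$, the function $m$ is a convex mean of some of the $z_i$ with $i\le j$. Consequently $f^+$ is the same mean of the functions
$$f+\gamma N+z_i=\hat f_i+(\gamma-\sigma_i)N+\text{an affine function}.$$
These belong to $\mathcal S(\Lambda\beta/4,\beta/2)$. Their oscillation is at most $\frac94(\Lambda+1)\beta+\frac14\beta\le K\beta/2$. Lemma 1(a) completes the proof of Lemma 5.1, and with it that of Theorem 5. ∎

*Proof of Theorem 0.* A $C^2$ norm gives a $C^2$ bump function, and the finite-dimensional case is classical. So it suffices to prove the last assertion under our standing hypotheses.

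By Theorem 5, there are convex $C^2$ functions $h_k$ with $N\le h_k\le N+(1+N)/k$ and $h_k''\le CMN$. The sum $h=\sum_{k\ge1}2^{-k}h_k$ is convex and $C^2$, has bounded second derivative, and satisfies $0\le h\le2(1+N)$. It is uniformly convex on bounded sets, by the argument used for $N$ in Section 0.

Let $|\cdot|$ be an equivalent norm, and put $f_0(x)=\inf_y\{|y|^2+nN(x-y)\}$. This is the square of an equivalent norm, and $f_0''\le nMN$. It tends to $|\cdot|^2$ uniformly on bounded sets as $n\to\infty$. For $0<\varepsilon<1/6$, take $f$ from Theorem 5 and let $G$ be the even part of $f+\varepsilon h$. Then
$$f_0\le G\le f_0+3\varepsilon(1+N).$$
So the Minkowski functional $p$ of $\{G\le1\}$ is an equivalent norm. It is as close to $|\cdot|$ as we wish if $n$ is large and $\varepsilon$ is small.

On $\{G=1\}$ we have $G'(x)x\ge1-G(0)\ge1/2$, and the first two derivatives of $G$ are bounded there. The implicit function theorem, applied to $G(x/p(x))=1$, shows that $p$ is $C^2$ away from the origin, with bounded second derivative on the sphere.

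Finally, suppose that $p(x_j)=p(y_j)=1$ and $p((x_j+y_j)/2)\to1$. Then $G(x_j)+G(y_j)-2G((x_j+y_j)/2)\to0$. The same then holds for $h$, so $\|x_j-y_j\|\to0$. Thus $p$ is uniformly convex. ∎

We finish with two applications. A continuous polynomial $P$ is *separating* if $P(0)=0$ and $\inf_{\|x\|=1}|P(x)|>0$.

**Corollary 6.** *Every separable Banach space with a separating polynomial has an equivalent uniformly convex $C^2$ norm.*

*Proof of Corollary 6.* Compose $P$ with a smooth cutoff concentrated near 0, restrict to the unit ball, and extend by zero. This gives a $C^\infty$ bump function. Polynomials on $c_0$ are weakly sequentially continuous (the Bogdanowicz–Pełczyński theorem, see [HJ]), so the space does not contain $c_0$. Theorem 0 applies. ∎

**Corollary 7.** *A separable Banach space has an equivalent norm which is both locally uniformly convex and $C^2$ if and only if it has a $C^2$ bump function and does not contain $c_0$.*

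*Proof of Corollary 7.* Sufficiency follows from Theorem 0. Conversely, a space with a locally uniformly convex $C^2$ norm has a $C^2$ bump function and is superreflexive [FWZ], so it does not contain $c_0$. ∎
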